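\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}

\begin{document}

\title[Heat transport over bumpy boundaries]{The one-third bound on heat transport for convection over bumpy boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We study Rayleigh--B\'enard convection between rough no-slip walls at infinite or large Prandtl number. Our main result is the bound $\Nu\le C(\Ra\log\Ra)^{1/3}$ for piecewise smooth walls and for $C^{1,1/3}$ walls, uniformly in the size of the roughness. The best exponent previously known for rough no-slip walls was $1/2$. For walls that are only Lipschitz we obtain the exponent $2/5$. The same bounds hold in closed containers. The central step is a mesoscopic Lipschitz estimate for the velocity in terms of the heat flux, which is valid whatever the shape of the roughness.

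\section{Introduction}

This paper deals with the heat carried by a buoyancy-driven flow from a hot rough wall to a cold one. The transport is measured by the Nusselt number $\Nu$ and the forcing by the Rayleigh number $\Ra$. A boundary layer argument of Malkus \cite{Ma} predicts $\Nu\sim\Ra^{1/3}$. Whether roughness can change this exponent has long been debated. Exponents close to $1/2$ have been measured \cite{RCCH} and computed \cite{TSW} over rough plates, whereas the simulations in \cite{ZSVL} suggest that they are transient.

As a rigorous upper bound, the one-third law is known between flat plates when the Prandtl number $\Pra$ is large. For $\Pra=\infty$, Constantin and Doering \cite{CD} proved $\Nu\lesssim\Ra^{1/3}(\log\Ra)^{2/3}$. The logarithmic factor was reduced to $(\log\Ra)^{1/3}$ by Doering, Otto and Reznikoff \cite{DOR} and to $(\log\log\Ra)^{1/3}$ by Otto and Seis \cite{OS}, and was removed by Chanillo and Malchiodi \cite{CM}. Large finite Prandtl numbers are treated by Wang \cite{Wa} and by Choffrut, Nobili and Otto \cite{CNO}; see the survey \cite{No}. All these proofs rely on the flat geometry. For rough no-slip walls, the best result we know is due to Goluskin and Doering \cite{GD}. They prove $\Nu\lesssim\Ra^{1/2}$ at every Prandtl number for graphs with square-integrable gradient. Curved walls with Navier slip are studied in two dimensions by Bleitner and Nobili \cite{BN}.

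Our aim is to show that the exponent $1/3$ survives roughness. The approach comes from the regularity theory for flows over bumpy boundaries of Higaki and Prange \cite{HP}, which builds on \cite{AL,KP} and is continued in \cite{HPZ}. Its principle is that, above the scale of the bumps, a flow inherits a Lipschitz estimate from the flat wall, and that the local geometry matters only below that scale. The estimates are obtained by comparing the flow, scale after scale, with polynomial solutions in a half-space.

We consider the Boussinesq system
\begin{equation}\tag{RB}\label{RB}
\left\{
\begin{array}{ll}
\Pra^{-1}(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=\Ra\,T{\bf e}_3,\quad\nabla\cdot u=0&\mbox{in }\Omega\\
\partial_tT+u\cdot\nabla T=\Delta T&\mbox{in }\Omega\\
u=0\ \mbox{ on }\partial\Omega,\qquad T=1\ \mbox{ on }\Gamma_1,\qquad T=0\ \mbox{ on }\Gamma_0,
\end{array}\right.
\end{equation}
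with $\Ra\ge2$, $\Pra\in(0,\infty]$ and $0\le T\le1$, in two kinds of domains.

An \emph{$\ep$-layer}, $\ep\in(0,\frac14]$, is a Lipschitz domain with
\[
\T\times(\ep,1-\ep)\subset\Omega\subset\T\times(0,1),
\]
where $\T$ is a flat two-dimensional torus with arbitrary periods. The hot wall $\Gamma_1$ and the cold wall $\Gamma_0$ are the parts of $\partial\Omega$ in $\{x_3\le\ep\}$ and in $\{x_3\ge1-\ep\}$. We set $\Gamma=\Gamma_1$. Integrals over $\Omega$ and $\Gamma$ are taken per unit horizontal area.

A \emph{container} is a bounded Lipschitz domain $\Omega\subset\R^3$ with two disjoint compact sets $\Gamma_0,\Gamma_1\subset\partial\Omega$ of positive area. The rest of the boundary is insulating. In this case we set $\Gamma=\partial\Omega$ and $\ep=1$.

In both cases the mean heat flux through $\Gamma_1$ is
\begin{equation}\label{defNu}
\Nu=\limsup_{t\to\infty}\frac1t\int_0^t\!\int_\Omega|\nabla T|^2 .
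\end{equation}

We measure the flatness of $\Gamma$ by numbers in the style of Jones \cite{Jo}. For $x\in\Gamma$, let $\beta(x,r)$ be the smallest $b\in[0,1]$ for which some unit vector $\nu=\nu(x,r)$ satisfies
\begin{equation}\label{defbeta}
B_r(x)\cap\{(y-x)\cdot\nu>br\}\subset B_r(x)\cap\Omega\subset\{(y-x)\cdot\nu\ge-br\}.
\end{equation}
The minimum is attained and is lower semicontinuous in $x$. Given $\Lambda\ge1$ and $\alpha\ge0$, we say that $\Gamma$ is \emph{of class $(\Lambda,\alpha)$} if the following two conditions hold.
\begin{itemize}
\item[(W1)] For each $x\in\Gamma$ there are Cartesian coordinates centered at $x$ and a $\Lambda$-Lipschitz function $\gamma$ such that $\Omega\cap B_{\ep/\Lambda}=\{y_3>\gamma(y')\}\cap B_{\ep/\Lambda}$.
\item[(W2)] $\int_\Gamma\beta(x,r)^2\dd\sigma(x)\le\Lambda(r/\ep)^{2\alpha}$ for all $0<r\le\ep/\Lambda$.
\end{itemize}

\subsection*{Outline and novelty of our results}

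The results hold for all weak solutions, as defined in Section \ref{sec.prelim}. The bracket $\langle\cdot\rangle$ denotes the long time average defined there.

\begin{theorem}[mesoscopic Lipschitz estimate]\label{th.lip}
There is an absolute constant $C$ such that, for $\Pra=\infty$, in every $\ep$-layer and for all $r\in[\ep,1]$,
\begin{equation}\label{est.lip}
\frac1r\av{\int_{\Omega\cap\{x_3<r\}}|\nabla u|^2}\le C\,\Ra\,\Nu\,\log\frac2r .
\end{equation}
\end{theorem}

The energy balance gives $\langle\int_\Omega|\nabla u|^2\rangle\le\Ra\,\Nu$. Thus \eqref{est.lip} says that, up to a logarithm, the dissipation does not concentrate at the wall at any scale above the roughness.

\begin{theorem}[rough layers]\label{th.layer}
Let $\Pra=\infty$ and let $\Omega$ be an $\ep$-layer.

\noindent{\rm(i)} If the hot wall is of class $(\Lambda,\frac13)$, then
\[
\Nu\le C(\Ra\log\Ra)^{1/3}.
\]
{\rm(ii)} If the hot wall is of class $(\Lambda,\alpha)$ with $0\le\alpha<\frac13$, then
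\[
\Nu\le C(\Ra\log\Ra)^{1/3}+C\Big(\ep^{1-3\alpha}\,\Ra^2\log\frac2\ep\Big)^{\frac1{5+3\alpha}}.
\]
{\rm(iii)} Without any further assumption on the walls,
\[
\Nu\le C(\Ra\log\Ra)^{1/3}+C\ep^2\,\Ra\log\frac2\ep .
\]
The constant $C$ depends only on $\Lambda$ in {\rm(i)} and {\rm(ii)}, and is absolute in {\rm(iii)}.
\end{theorem}

\begin{remark}\label{rem.ex}
(i) For $\alpha=0$, condition (W2) follows from (W1) after enlarging $\Lambda$; see \eqref{area}. Hence $\Nu\le C\Ra^{2/5}$ over $x_3=\ep\gamma(x'/\ep)$ for any Lipschitz $\gamma$ with values in $[0,1]$, uniformly in $\ep$. If $\gamma\in C^{1,\alpha}$, then $\beta(x,r)\le C(r/\ep)^\alpha$, and the wall is of class $(\Lambda,\alpha)$.

\noindent(ii) Let $\Gamma$ be the dilate by $\ep$ of a fixed periodic Lipschitz surface that has, in each period, finitely many $C^2$ faces meeting along edges of finite length. Then $\beta\le Cr/\ep$ outside a neighborhood of the edges of area $Cr/\ep$, so (W2) holds with $\alpha=\frac12$. Theorem \ref{th.layer} (i) therefore covers sinusoids, V-grooves, pyramids and square blocks. Their size $\ep$ may depend on $\Ra$ in any way.

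\noindent(iii) By Theorem \ref{th.layer} (iii), roughness of any shape with $\ep\le(\Ra\log\Ra)^{-1/3}$ leaves the one-third bound intact.
\end{remark}

\begin{theorem}[closed containers]\label{th.cont}
Let $\Pra=\infty$ and let $\Omega$ be a container whose boundary is of class $(\Lambda,\alpha)$ with $0\le\alpha\le\frac13$. Then
\[
\Nu\le C(\Ra\log\Ra)^{1/3}+C\Ra^{\frac2{5+3\alpha}},
\]
where $C$ depends only on the container and on $\Lambda$. In particular $\Nu\le C(\Ra\log\Ra)^{1/3}$ in a box or a circular cylinder, and $\Nu\le C\Ra^{2/5}$ in every container.
\end{theorem}

\begin{theorem}[large Prandtl numbers]\label{th.Pr}
The bounds of Theorems \ref{th.layer} and \ref{th.cont} hold for all Leray--Hopf solutions of \eqref{RB} when $\Pra\ge C_*\Ra$. In a layer, $C_*$ depends only on $\T$ and, for {\rm(i)} and {\rm(ii)}, on $\Lambda$. In a container it depends only on the container and on $\Lambda$.
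\end{theorem}

\begin{remark}
(i) We prove upper bounds only. We do not know whether the exponents for $\alpha<\frac13$ are optimal, nor whether the logarithm can be removed over rough walls. Between flat plates, \cite{OS,CM} are sharper than Theorem \ref{th.layer}.

\noindent(ii) The range $\Pra\gtrsim\Ra$ is the one considered in \cite{Wa} for flat plates. It is narrower than the range in \cite{CNO}. Nothing is claimed at Prandtl numbers of order one.
\end{remark}

Three features of these results appear to be new.

(I) The exponent $1/3$ is reached for non-flat no-slip walls, which may have corners and need not be graphs.

(II) At $\Pra=\infty$ the bounds in layers are uniform in the size of the roughness and in the aspect ratio.

(III) No-slip side walls are allowed.

\subsection*{Difficulties and strategy}

A Lipschitz estimate in terms of the size of the force gives only $|\nabla u|\lesssim\Ra$, which leads back to $\Nu\lesssim\Ra^{1/2}$. We need instead an estimate in terms of the \emph{work} of the force, because the work done at each height is controlled by the heat flux. To get it, we test the equations against a solenoidal field whose vertical component is $g(x_3)u_3$. The weight $g(z)=1/z$ and the substitution that reveals its positivity are taken from the flat case \cite{DOR,OS}. We extend this positivity to the whole velocity, including the part that is driven only through the roughness. We then make $g$ constant across the rough zone, so that the test field vanishes on the wall whatever its shape. In line with the principle of \cite{HP}, the resulting error is small at scales $r\gg\ep$. No boundary layer corrector is needed.

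Below the scale $\ep$ we must estimate the velocity normal to the wall, since it alone carries heat across the thermal boundary layer. Second derivatives of $u$ are unbounded near corners, so the argument of \cite{CD} is not available. We run an iteration as in \cite{HP}, with two changes. The building blocks are quadratic, and compactness is replaced by a comparison whose error is linear in $\beta$. As in \cite{HP}, incompressibility forces the normal component of the building blocks to vanish to second order. The linear dependence on $\beta$ comes from a solenoidal version of Savar\'e's translation argument \cite{Sa}.

\subsection*{Outline of the paper}
Section \ref{sec.prelim} collects the heat flux identities and some geometric facts. Theorem \ref{th.lip} is proved in Section \ref{sec.meso}. Section \ref{sec.small} treats the scales below the roughness. Theorems \ref{th.layer}--\ref{th.Pr} are proved in Section \ref{sec.main}. Appendix \ref{app} recalls three classical facts about the half-space.

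\subsection*{Notations}
We write $x=(x',x_3)$, $N_r=\{y:{\rm dist}(y,\Gamma)<r\}$, and $B_r^+=B_r(0)\cap\{y_3>0\}$. The norm of $L^2(\Omega)$ is $\|\cdot\|$. Functions in $H^1_0(\Omega)$ are extended by zero. In a layer, integrals over $\Omega$, $\Gamma$, $N_r$ and horizontal slabs are taken over one period and divided by $|\T|$. Integrals over balls are ordinary integrals of the periodic extension to $\R^3$.

We set $\V=\{\varphi\in H^1_0(\Omega)^3:\nabla\cdot\varphi=0\}$. Since $\Omega$ is Lipschitz, a solenoidal $H^1$ field that vanishes a.e.\ outside $\Omega$ belongs to $\V$. For $f\in H^{-1}(\Omega)^3$, the Stokes solution $\G f\in\V$ is defined by $\int_\Omega\nabla\G f\cdot\nabla\varphi=f(\varphi)$ for all $\varphi\in\V$. In a layer, periodizing the test fields shows that $\G f$ is also a local weak solution in the lift of $\Omega$ to $\R^3$.

\section{Preliminaries}\label{sec.prelim}

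\subsection{Weak solutions and the heat flux}

Let $H_D$ be the space of functions in $H^1(\Omega)$ that vanish on $\Gamma_0\cup\Gamma_1$. A weak solution is a pair $u\in L^2_{loc}([0,\infty);\V)$, $T\in L^2_{loc}([0,\infty);H^1(\Omega))$ such that $0\le T\le1$, $T$ takes the prescribed values on $\Gamma_0$ and $\Gamma_1$, and
\begin{equation}\label{weakT}
\partial_tT(\varphi)=\int_\Omega(Tu-\nabla T)\cdot\nabla\varphi\qquad\mbox{for all }\varphi\in H_D .
\end{equation}
If $\Pra=\infty$ we require $u(t)=\Ra\,\G(T(t){\bf e}_3)$. If $\Pra<\infty$ we require $u$ to be a Leray--Hopf solution. This means that $u$ is weakly continuous in $L^2$, solves the momentum equation against test fields in $H^1_{loc}([0,\infty);\V)$, and satisfies the energy inequality from time $0$. The condition $0\le T\le1$ is propagated from the initial data by the maximum principle.

The energy inequalities for $u$ and $T$ show that
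\[
\Pra^{-1}\|u(t)\|^2+\int_0^t\big(\|\nabla u\|^2+\|\nabla T\|^2\big)=O(1+t).
\]
We fix times $t_n\to\infty$ that realize the upper limit in \eqref{defNu}, and a Banach limit ${\rm LIM}$. We set $\langle f\rangle={\rm LIM}\,t_n^{-1}\int_0^{t_n}f$. This average is linear and positive, so it satisfies the Cauchy--Schwarz inequality. It vanishes on derivatives of functions that are $o(t)$, and $\langle\|\nabla T\|^2\rangle=\Nu$.

\begin{lemma}\label{lem.flux}
Let $\Pra\in(0,\infty]$.

\noindent{\rm(i)} If $\tau$ is Lipschitz, $\tau=1$ on $\Gamma_1$ and $\tau=0$ on $\Gamma_0$, then
\begin{equation}\label{flux1}
\Nu=\av{\int_\Omega(\nabla T-Tu)\cdot\nabla\tau}.
\end{equation}
In particular,
\begin{equation}\label{flux2}
\Nu\le\|\nabla\tau\|^2+2\av{\int_\Omega|u\cdot\nabla\tau|}.
\end{equation}
{\rm(ii)} In a layer, every positive nonincreasing $g\in C^1([0,1])$ satisfies
\begin{equation}\label{flux3}
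\av{\int_\Omega g(x_3)Tu_3}\le\Nu\int_0^1g .
\end{equation}
{\rm(iii)} We have $\langle\|\nabla u\|^2\rangle\le\Ra\langle\int_\Omega Tu_3\rangle\le C\,\Ra\,\Nu$, with $C=1$ in a layer.
\end{lemma}

\begin{proof}
(i) Test \eqref{weakT} with $T-\tau$ and use $\int_\Omega Tu\cdot\nabla T=0$. This gives \eqref{flux1}, and \eqref{flux2} follows from Young's inequality.

(ii) We first prove, in layers and in containers, that every Lipschitz function $G$ satisfies
\begin{equation}\label{flux4}
\av{\int_\Omega(Tu-\nabla T)\cdot\nabla G}\le\Nu\,\big(\sup_\Omega G-\inf_\Omega G\big).
\end{equation}
Let $F\in C^2([0,1])$ with $F'(0)=F'(1)=0$. Then $F'(T)G\in H_D$. Testing with this function and using the chain rule in time, which is justified by mollification, we get
\begin{equation}\label{renorm}
\av{\int_\Omega\big(F(T)u-\nabla F(T)\big)\cdot\nabla G}=\av{\int_\Omega F''(T)|\nabla T|^2G}.
\end{equation}
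Given a continuous function $b$, the choice $G=1$ and $F''=b-\int_0^1b$ gives
\begin{equation}\label{equi}
\av{\int_\Omega b(T)|\nabla T|^2}=\Nu\int_0^1b .
\end{equation}
Now take $F(0)=0$ and $F''=b_0-b_1$. Here $b_0,b_1\ge0$ are continuous, have integral one, and are supported in $[0,\eta]$ and $[1-\eta,1]$ respectively. By \eqref{equi}, the right side of \eqref{renorm} is at most $\Nu(\sup G-\inf G)$. Moreover $|F(T)-T|\le2\eta$, and \eqref{equi} gives $\langle\|\nabla F(T)-\nabla T\|^2\rangle\le2\eta\,\Nu$. Letting $\eta\to0$ proves \eqref{flux4}.

In a layer, take $G(x)=\int_0^{x_3}g$. Extend $T$ by $1$ in the hot solid and by $0$ in the cold one. Then
\[
\int_\Omega g\,\partial_3T=-g(0)-\int_{\T\times(0,1)}g'T\le-g(1)<0,
\]
and \eqref{flux3} follows.

(iii) The first inequality is the averaged energy inequality. In a layer, the second is \eqref{flux3} with $g=1$. In a container, \eqref{flux4} with $G=x_3$ gives $\langle\int_\Omega Tu_3\rangle\le C\Nu+C\Nu^{1/2}$. This suffices, because the boundary values of $T$ and the Poincar\'e inequality give $\Nu\ge c>0$.
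\end{proof}

\subsection{Some useful estimates}\label{subsec.geo}

Assume (W1) and set $r_0=\ep/(2\Lambda)$. Let $\Sigma$ be the solid bounded by $\Gamma$. Thus $\Sigma=\{x_3\le\ep\}\setminus\Omega$ in a layer and $\Sigma=\R^3\setminus\Omega$ in a container. In this subsection and in Section \ref{sec.small}, constants depend only on $\Lambda$, and on the container if there is one.

Let $0<r\le r_0$. The area of $\Gamma\cap B_r(y)$ is at most $Cr^2$ for all $y$. It is at least $cr^2$ if $y\in N_{r/2}$. By Fubini's theorem, every $f\ge0$ (periodic in the case of a layer) satisfies
\begin{equation}\label{fub}
c\int_{N_{r/2}}f\le\frac1{r^2}\int_\Gamma\int_{B_r(x)}f\dd y\dd\sigma(x)\le C\int_{N_r}f .
\end{equation}
We take $f=1$, first with $r=r_0$, where $|N_{r_0}|\le C\ep$, and then with general $r$. This gives
\begin{equation}\label{area}
\sigma(\Gamma)\le C,\qquad|N_{r/2}|\le Cr .
\end{equation}
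Finally, $|B_r(x)\cap\Sigma|\ge cr^3$ for $x\in\Gamma$. Hence
\begin{equation}\label{poinc}
\|\varphi\|_{L^2(B_r(x))}\le Cr\|\nabla\varphi\|_{L^2(B_r(x))}\qquad\mbox{for }\varphi\in H^1_0(\Omega).
\end{equation}

\section{The mesoscopic estimate}\label{sec.meso}

In this section $\Omega$ is an arbitrary $\ep$-layer and all constants are absolute. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\begin{proposition}\label{prop.weight}
There is $K_0\ge4$ with the following property. For $K_0\ep\le r\le1$ there is a smooth, positive, nonincreasing function $g$ on $[0,1]$ with
\begin{equation}\label{gbounds}
g(z)\le\frac C{z+r},\qquad|g'(z)|\le\frac C{(z+r)^2},
\end{equation}
such that, for all $f\in L^2(\Omega)$, the field $U=\G(f{\bf e}_3)$ satisfies
\begin{equation}\label{est.weight}
\frac1{16r}\int_{\{x_3<r\}}|\nabla U|^2\le\int_\Omega g(x_3)fU_3+C\|\nabla U\|^2 .
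\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the test fields.} The zero extension of $U$ is a solenoidal field in $H^1_0(\T\times(0,1))^3$. We expand it in a Fourier series in $x'$ and write $z=x_3$. For a frequency $k\ne0$, with $\kappa=|k|$, incompressibility gives
\[
\hat U_k=\Big(\frac{ik}\kappa\psi'+\frac{k^\perp}\kappa v,\ \kappa\psi\Big),\qquad\psi\in H^2_0(0,1),\quad v\in H^1_0(0,1).
\]
For $k=0$ the vertical component vanishes. We treat each horizontal component of $\hat U_0$ as a function $v$, with $\kappa=0$ and $\psi=0$.

For $g\in C^2([0,1])$, let $U_g$ be the field obtained by replacing $(\psi,v)$ by $(g\psi,gv)$ in each mode. It is real and solenoidal, and it lies in $H^1_0(\T\times(0,1))^3$. Its vertical component is $gU_3$, and $U_g=gU$ on any slab where $g$ is constant. By Parseval's identity, $Q_g:=\int\nabla U\cdot\nabla U_g$ equals
\begin{multline}\label{Qg}
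\sum_k{\rm Re}\int_0^1\Big(\psi''\overline{(g\psi)''}+2\kappa^2\psi'\overline{(g\psi)'}+\kappa^4g|\psi|^2\\
+v'\overline{(gv)'}+\kappa^2g|v|^2\Big)\dd z .
\end{multline}
For $g=1$, the sum of the integrands is the horizontal mean of $|\nabla U|^2$ at height $z$.

\emph{Step 2: positivity.} Let $Z=z+r$, $g_0=1/Z$ and $\phi=\psi/Z\in H^2_0(0,1)$. Then $\psi'=Z\phi'+\phi$ and $\psi''=Z\phi''+2\phi'$. Therefore
\[
{\rm Re}\int_0^1\psi''\overline{\phi''}=\int_0^1Z|\phi''|^2,\qquad{\rm Re}\int_0^1\psi'\overline{\phi'}=\int_0^1Z|\phi'|^2 .
\]
On $(0,r)$ we have $r\le Z\le2r$. Moreover $\int_0^r|h|^2\le\frac{r^2}2\int_0^r|h'|^2$ for $h=\phi$ and for $h=\phi'$. Hence
\[
\int_0^r|\psi''|^2\le8r\int_0^1Z|\phi''|^2,\qquad\int_0^r|\psi'|^2\le5r\int_0^1Z|\phi'|^2,
\]
and $\int_0^r|\psi|^2\le2r\int_0^1g_0|\psi|^2$. The computations for $\psi'$ and $\psi$ apply to $v'$ and $v$ as well. Summing over $k$, we obtain
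\begin{equation}\label{coerc}
Q_{g_0}\ge\frac1{8r}\int_{\{x_3<r\}}|\nabla U|^2 .
\end{equation}

\emph{Step 3: the rough zones.} Set $g=g_0+e$, where
\[
e(z)=\chi\Big(\frac z\ep\Big)\big(g_0(0)-g_0(z)\big)+\chi\Big(\frac{1-z}\ep\Big)\big(g_0(1)-g_0(z)\big).
\]
Then $g$ is positive and nonincreasing, and it satisfies \eqref{gbounds}. It is constant on $[0,\ep]$ and on $[1-\ep,1]$. So $U_g$ vanishes outside $\Omega$ and belongs to $\V$. Testing the equation with $U_g$ gives
\[
Q_{g_0}+Q_e=Q_g=\int_\Omega gfU_3 .
\]
For $j=0,1,2$ we have $|e^{(j)}|\le C\ep^{1-j}r^{-2}$ on $[0,2\ep]$ and $|e^{(j)}|\le C\ep^{1-j}$ on $[1-2\ep,1]$, and $e=0$ elsewhere. The functions $\psi$, $\psi'$ and $v$ vanish at $z=0$ and $z=1$. The Poincar\'e inequality on these two intervals and \eqref{Qg} therefore give
\[
|Q_e|\le\frac{C\ep}{r^2}\int_{\{x_3<2\ep\}}|\nabla U|^2+C\ep\|\nabla U\|^2 .
\]
If $r\ge K_0\ep$ with $K_0$ large, the first term is at most half of the right side of \eqref{coerc}. This proves \eqref{est.weight}.
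\end{proof}

\begin{proof}[Proof of Theorem \ref{th.lip}]
Let $K_0\ep\le r\le1$. Apply \eqref{est.weight} at each time with $f=\Ra\,T$, and average. Since $\int_0^1g\le C\log(2/r)$, Lemma \ref{lem.flux} (ii) and (iii) give \eqref{est.lip}. If $\ep\le r<K_0\ep\le1$, we use the estimate at the scale $K_0\ep$. If $K_0\ep>1$, then $r\ge1/K_0$ and Lemma \ref{lem.flux} (iii) suffices.
\end{proof}

\section{Regularity for the Stokes equations below the roughness scale}\label{sec.small}

Throughout this section $\Gamma$ satisfies (W1). In the first two subsections, $U=\G f$ with $|f|\le\Ra$. For $x\in\Gamma$ and $0<r\le r_0$ we set
\[
\|\varphi\|_{x,r}=\Big(r^{-3}\int_{B_r(x)}|\varphi|^2\Big)^{1/2},\qquad S(x,r)=\|\nabla U\|_{x,r}.
\]
The rescaled field $r^{-1}U(x+ry)$ solves the Stokes equations in the rescaled domain, with a force bounded by $F=r\Ra$. This rescaling leaves $S$ and $\beta$ unchanged. We use it to reduce local statements to the case $x=0$, $r=1$.

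\subsection{Energy in thin layers}

\begin{lemma}\label{lem.thin}
For $x\in\Gamma$, $0<r\le r_0$ and $h>0$,
\[
\int_{B_{r/2}(x)\cap N_h}|\nabla U|^2\le Chr^2\big(S(x,r)^2+r^2\Ra^2\big).
\]
\end{lemma}

\begin{proof}
Rescale, and use the coordinates of (W1). We may assume that $s=(1+\Lambda)h$ is small, since otherwise the claim is trivial. Take $\eta\in C_0^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. The map $\Phi(y)=y-s\eta(y){\bf e}_3$ is a diffeomorphism of $B_1$ that is the identity near $\partial B_1$. Consider the Piola transform
\[
\widetilde U=A\,(U\circ\Phi),\qquad A=(\det D\Phi)(D\Phi)^{-1}.
\]
It is solenoidal. Since $\Phi$ moves points downward, $\widetilde U$ vanishes in $B_1\setminus\Omega$. Thus $\widetilde U-U$ is an admissible test field. Points of $B_{1/2}\cap N_h$ satisfy $y_3-\gamma(y')<s$, so $\widetilde U$ vanishes there too.

We have $\|A-I\|_{C^1}+\|D\Phi-I\|_{L^\infty}\le Cs$. A change of variables gives
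\[
\|\nabla\widetilde U\|_{L^2(B_1)}^2\le\|\nabla U\|^2_{L^2(B_1)}+Cs\|U\|_{H^1(B_1)}^2 .
\]
Integrating along the diffeomorphisms $y-\lambda s\eta(y){\bf e}_3$, $0\le\lambda\le1$, gives $\|\widetilde U-U\|_{L^2(B_1)}\le Cs\|U\|_{H^1(B_1)}$. By the equation and \eqref{poinc},
\begin{align*}
\int_{B_{1/2}\cap N_h}|\nabla U|^2&\le\int_{B_1}|\nabla(\widetilde U-U)|^2\\
&=\int_{B_1}\big(|\nabla\widetilde U|^2-|\nabla U|^2\big)-2\int_{B_1\cap\Omega}f\cdot(\widetilde U-U)\\
&\le Cs\big(S(0,1)^2+F^2\big).\qedhere
\end{align*}
\end{proof}

\subsection{Approximation and iteration lemmas}

Fix $x\in\Gamma$. For a unit vector $\nu$, let $\mathcal P_\nu$ be the space of solenoidal polynomial fields of degree at most two that vanish on the plane $(y-x)\cdot\nu=0$. Each $P\in\mathcal P_\nu$ solves the homogeneous Stokes equations, because the constant vector $\Delta P$ is a gradient. Its linear part is $((y-x)\cdot\nu)a$ with $a\cdot\nu=0$. Hence
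\begin{equation}\label{normalP}
|P(y)\cdot\nu|\le C|\nabla^2P|\,|y-x|^2 .
\end{equation}
Let $P^+$ be equal to $P$ where $(y-x)\cdot\nu>0$ and to zero elsewhere.

Let $P_r$ minimize $\|U-P^+\|_{x,r}$ over $\mathcal P_{\nu(x,r)}$, and define the excess
\[
X(r)=r^{-1}\|U-P_r^+\|_{x,r}.
\]
Since $P_r^+$ is an orthogonal projection of $U$, \eqref{poinc} gives
\begin{equation}\label{trivial}
X(r)+|\nabla P_r(x)|+r|\nabla^2P_r|\le CS(x,r).
\end{equation}

\begin{lemma}\label{lem.approx}
There is an absolute constant $\theta\in(0,\frac18)$ such that the following holds. Set
\[
\omega(x,r)=\big(\beta(x,r)+\beta(x,\theta r)\big)S(x,r)+r\Ra .
\]
Then, for $0<r\le r_0$,
\begin{align}
X(\theta r)&\le\theta^{3/2}X(r)+C\omega(x,r),\label{step1}\\
r|\nabla^2P_{\theta r}-\nabla^2P_r|&\le C\big(X(r)+\omega(x,r)\big).\label{step2}
\end{align}
\end{lemma}

\begin{proof}
Rescale and rotate so that $x=0$, $r=1$ and $\nu(0,1)={\bf e}_3$. Write $\beta$, $S$, $\omega$ for the values at $(0,1)$. Constants $C_\theta$ may depend on $\theta$, which is fixed at the end. If $\beta\ge\frac1{20}$, both claims follow from \eqref{trivial} and $S(0,\theta)\le\theta^{-3/2}S$. So assume $\beta<\frac1{20}$.

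\emph{Step 1: comparison with a flow over a flat wall.} By \eqref{defbeta}, the field $V(y)=U(y+\beta{\bf e}_3)$ solves the Stokes equations in $B_{1/2}^+$ with a force bounded by $F$, and $U=0$ in $B_1\cap\{y_3<-\beta\}$. Integration along vertical lines gives
\[
\|V-U\|_{L^2(B_{1/3})}+\|U\|_{L^2(B_{1/3}\cap\{y_3<0\})}\le2\beta S .
\]
If $\beta>0$ and $|y'|<\frac25$, the segment $\{y'\}\times[-2\beta,2\beta]$ meets $\Gamma$. Hence $\{y'\}\times(-\beta,\beta)\subset B_{1/2}\cap N_{4\beta}$. By Lemma \ref{lem.thin},
\[
\int_{|y'|<2/5}|V(y',0)|^2\dd y'\le2\beta\int_{B_{1/2}\cap N_{4\beta}}|\nabla U|^2\le C\beta^2(S^2+F^2)\le C\omega^2 .
\]
If $\beta=0$, this trace is zero.

Let $\zeta(y')$ be a smooth cut-off that equals $1$ for $|y'|\le\frac13$ and is supported in $|y'|<\frac25$. Let $w_1$ be the Stokes extension of $\zeta V(\cdot,0)$ to $\R^3_+$. Let $w_2$ be the solution in $\R^3_+$ with zero boundary values whose force is that of $V$ restricted to $B_{1/2}^+$. By Lemma \ref{lem.half} (i) and (ii), these fields belong to $H^1(B_{1/2}^+)$ and have $L^2(B_{1/2}^+)$ norm at most $C\omega$. The field $v=V-w_1-w_2$ solves the homogeneous Stokes equations in $B_{1/3}^+$ and vanishes on the flat part of the boundary. It satisfies
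\begin{equation}\label{compare}
\|U-v{\bf 1}_{\{y_3>0\}}\|_{L^2(B_{1/3})}\le C\omega .
\end{equation}

\emph{Step 2: Taylor expansion.} Lemma \ref{lem.half} (iii), applied to $v-P_1$, gives
\[
\|v-P_1\|_{C^3(\overline{B_{1/4}^+})}\le C_0X(1)+C\omega
\]
with $C_0$ absolute. The second order Taylor polynomial $Q$ of $v$ at $0$ belongs to $\mathcal P_{{\bf e}_3}$. Since $\nabla^3P_1=0$, Taylor's formula and \eqref{compare} yield
\begin{equation}\label{taylor}
\begin{split}
\theta^{-1}\|U-Q^+\|_{0,\theta}&\le C_1\theta^2X(1)+C_\theta\omega,\\
|\nabla^2Q-\nabla^2P_1|&\le C(X(1)+\omega),
\end{split}
\end{equation}
with $C_1$ absolute. By \eqref{trivial}, the coefficients of $Q$ are bounded by $C(S+F)$.

\emph{Step 3: tilting the plane.} Let $\nu'=\nu(0,\theta)$ and $a=|\nu'-{\bf e}_3|$. If $a>0$, the point $y=\frac\theta{2a}({\bf e}_3-\nu')$ satisfies $y_3=\theta a/4$ and $y\cdot\nu'=-\theta a/4$. It cannot lie both in $\Omega$ and outside $\Omega$. So \eqref{defbeta} gives $a\le4\max\{\beta/\theta,\beta(0,\theta)\}$.

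Let $R$ be a rotation with $R{\bf e}_3=\nu'$ and $|R-I|\le Ca$. Set $\widetilde Q(y)=RQ(R^{-1}y)$, so that $\widetilde Q\in\mathcal P_{\nu'}$ and $\widetilde Q^+(y)=RQ^+(R^{-1}y)$. The field $Q^+$ vanishes at $0$ and is Lipschitz on $B_1$ with constant $C(S+F)$. Therefore
\[
\theta^{-1}\|\widetilde Q^+-Q^+\|_{0,\theta}+|\nabla^2\widetilde Q-\nabla^2Q|\le Ca(S+F)\le C_\theta\omega .
\]
Together with \eqref{taylor}, this gives
\[
X(\theta)\le\theta^{-1}\|U-\widetilde Q^+\|_{0,\theta}\le C_1\theta^2X(1)+C_\theta\omega .
\]
Choosing $C_1\theta^{1/2}\le1$ proves \eqref{step1}. Finally, $\|P_\theta^+-\widetilde Q^+\|_{0,\theta}\le2\|U-\widetilde Q^+\|_{0,\theta}$, and hence $|\nabla^2P_\theta-\nabla^2\widetilde Q|\le C_\theta(X(1)+\omega)$. The three estimates on second derivatives add up to \eqref{step2}.
\end{proof}

From now on we write $r_j=\theta^jr_0$.

\begin{lemma}\label{lem.iter}
For all $x\in\Gamma$ and $n\ge0$,
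\[
\|U\cdot\nu(x,r_n)\|_{x,r_n}\le Cr_n^2\Big(\frac{S(x,r_0)}{r_0}+\sum_{j<n}\frac{\omega(x,r_j)}{r_j}\Big).
\]
\end{lemma}

\begin{proof}
Let $M$ be the quantity in parentheses and let $a_j=X(r_j)/r_j$. By \eqref{step1}, $a_{j+1}\le\theta^{1/2}a_j+C\omega(x,r_j)/r_j$. Summing and using \eqref{trivial} at the scale $r_0$, we find $\sum_{j\le n}a_j\le CM$. Then \eqref{step2} and \eqref{trivial} give $|\nabla^2P_{r_n}|\le CM$. By \eqref{normalP}, the norm to be estimated is at most $r_n^2(a_n+C|\nabla^2P_{r_n}|)$.
\end{proof}

\subsection{The flux across the thermal boundary layer}

We now take $U(t)=\Ra\,\G(T(t){\bf e}_3)$, and we set
\begin{equation}\label{defS}
E=\av{\int_{N_{r_0}}|\nabla U|^2},\qquad S_*=(E/\ep)^{1/2}+(E\,\Ra)^{1/3}.
\end{equation}

\begin{lemma}\label{lem.shear}
For all $0<h\le r_0$ we have $\big\langle\int_\Gamma S(x,h)^2\dd\sigma\big\rangle\le CS_*^2$.
\end{lemma}

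\begin{proof}
Denote the left side by $\mathcal S(h)^2$. By \eqref{fub},
\[
\mathcal S(h)^2\le\frac Ch\av{\int_{N_h}|\nabla U|^2}\le\frac{CE}h .
\]
Let $4h\le r\le r_0$. Apply the first inequality in \eqref{fub} at the radius $r/2$ to ${\bf 1}_{N_h}|\nabla U|^2$, and then use Lemma \ref{lem.thin} and \eqref{area}. This gives $\langle\int_{N_h}|\nabla U|^2\rangle\le Ch(\mathcal S(r)^2+r^2\Ra^2)$. Hence
\[
\mathcal S(h)^2\le C\big(E/r+r^2\Ra^2\big)\qquad\mbox{whenever }h\le r\le r_0,
\]
the case $r<4h$ being immediate. Let $\ell=(E/\Ra^2)^{1/3}$. If $\ell<h$, then $\mathcal S(h)^2\le CE/\ell=C(E\,\Ra)^{2/3}$. If $h\le\ell\le r_0$, the choice $r=\ell$ gives the same bound. If $\ell>r_0$, the choice $r=r_0$ gives $\mathcal S(h)^2\le CE/r_0$.
\end{proof}

\begin{proposition}\label{prop.normal}
Let $\Gamma$ be of class $(\Lambda,\alpha)$ with $0\le\alpha\le\frac13$, and let $d=r_n$ for some $n\ge0$. There is a smooth function $\tau_d$, depending only on $\Omega$ and $d$, with
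\[
\tau_d=1\mbox{ on }\Gamma,\qquad\tau_d=0\mbox{ in }\Omega\setminus N_{d/4},\qquad|\nabla^j\tau_d|\le Cd^{-j}\quad(j=0,1,2),
\]
such that
\begin{equation}\label{est.normal}
\av{\int_\Omega|U\cdot\nabla\tau_d|+\int_{N_{d/4}}|U|}\le Cd^2\Ra\log\frac2d+Cd\Big(\frac d\ep\Big)^\alpha S_* .
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho$ be the standard radial mollifier, scaled to be supported in $\overline{B_{d/4}}$. By (W1), $\varrho*{\bf 1}_\Sigma\ge c_1$ on $\Gamma$ for some $c_1=c_1(\Lambda)>0$. Fix a smooth function $\zeta$ with $\zeta(0)=0$ and $\zeta=1$ on $[c_1,\infty)$. Then $\tau_d=\zeta(\varrho*{\bf 1}_\Sigma)$ has the first three properties.

Let $x\in\Gamma$, $\nu=\nu(x,d)$ and $H=\{(y-x)\cdot\nu<0\}$. In $B_d(x)$, the sets $\Sigma$ and $H$ differ by a set of volume at most $C\beta(x,d)d^3$. Hence $|\nabla\varrho*({\bf 1}_\Sigma-{\bf 1}_H)|\le C\beta(x,d)/d$ in $B_{d/2}(x)$. The vector $\nabla\varrho*{\bf 1}_H$ is parallel to $\nu$ and has length at most $C/d$. It follows that
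\[
|U\cdot\nabla\tau_d|\le\frac Cd\big(|U\cdot\nu|+\beta(x,d)|U|\big)\qquad\mbox{in }B_{d/2}(x).
\]
By Lemma \ref{lem.iter} and \eqref{poinc},
\[
\frac1{d^2}\int_{B_{d/2}(x)}|U\cdot\nabla\tau_d|\le Cd^2\Big(\frac{S(x,r_0)}{r_0}+\sum_{j\le n}\frac{\omega(x,r_j)}{r_j}\Big).
\]
We integrate over $\Gamma$ and average in time. The Cauchy--Schwarz inequality, (W2), \eqref{area} and Lemma \ref{lem.shear} give
\[
\av{\int_\Gamma\omega(x,r_j)\dd\sigma}\le C(r_j/\ep)^\alpha S_*+Cr_j\Ra .
\]
Therefore, by \eqref{fub},
\[
\av{\int_\Omega|U\cdot\nabla\tau_d|}\le Cd^2\Big((n+1)\Ra+S_*\sum_{j\le n}\frac{(r_j/\ep)^\alpha}{r_j}\Big).
\]
Here $n+1\le C\log(2/d)$. The sum is geometric and is bounded by a constant times its last term. In the same way, \eqref{fub}, \eqref{poinc} and Lemma \ref{lem.shear} give $\langle\int_{N_{d/4}}|U|\rangle\le Cd^2S_*$. Since $d\le(d/\ep)^\alpha$, this proves \eqref{est.normal}.
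\end{proof}

\section{Proof of the main results}\label{sec.main}

Set $\delta=(\Ra\log\Ra)^{-1/3}$. Then $\Ra^{-1/2}\le\delta\le1$ and $\log(2/\delta)\le C\log\Ra$. The function $d\mapsto d^2\log(2/d)$ is increasing on $(0,1]$, so
\begin{equation}\label{delta}
d^2\,\Ra\log\frac2d\le\frac C\delta\qquad\mbox{for }0<d\le\delta .
\end{equation}

\subsection{Proof of Theorems \ref{th.layer} and \ref{th.cont}}\label{subsec.inf}

In this subsection $\Pra=\infty$, so that $u=U$.

\begin{proof}[Proof of Theorem \ref{th.layer}]
We begin with (iii). Let $r=\max\{\ep,\delta/4\}\le\frac14$, and take $\tau=\chi(x_3/r)$ in \eqref{flux2}. The Poincar\'e inequality in $x_3$ and Theorem \ref{th.lip} give
\[
\Nu\le\frac Cr+\frac Cr\av{\int_{\{x_3<2r\}}|u|}\le\frac Cr+Cr\Big(\Ra\,\Nu\log\frac2r\Big)^{1/2}.
\]
Hence $\Nu\le C/r+Cr^2\Ra\log(2/r)$, and (iii) follows from \eqref{delta}.

We turn to (i) and (ii). If $\delta>r_0$, then $\ep<2\Lambda\delta$, and (iii) already gives $\Nu\le C/\delta$. So assume $\delta\le r_0$, and put $\lambda=\log(2/\ep)\le C\log\Ra$. Since $N_{r_0}\subset\{x_3<2\ep\}$, Theorem \ref{th.lip} gives $E\le C\ep\lambda\,\Ra\,\Nu$. Thus
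\begin{equation}\label{Sbound}
S_*\le C(\lambda\,\Ra\,\Nu)^{1/2}+C(\ep\lambda\,\Ra^2\,\Nu)^{1/3}.
\end{equation}
Let $d=r_n$ and take $\tau=\tau_d$ in \eqref{flux2}. By \eqref{area}, $\|\nabla\tau_d\|^2\le C/d$. Proposition \ref{prop.normal} and \eqref{Sbound} give
\begin{multline*}
\Nu\le\frac Cd+Cd^2\Ra\log\frac2d+Cd(\lambda\,\Ra\,\Nu)^{1/2}\\
+Cd^{1+\alpha}\ep^{\frac13-\alpha}(\lambda\,\Ra^2\,\Nu)^{1/3}.
\end{multline*}
We absorb the powers of $\Nu$ by Young's inequality, and use $\lambda\le\log(2/d)$. With
\[
\delta_1=\big(\ep^{1-3\alpha}\lambda\,\Ra^2\big)^{-\frac1{5+3\alpha}},
\]
the result reads
\begin{equation}\label{final}
\Nu\le\frac Cd+Cd^2\Ra\log\frac2d+\frac Cd\Big(\frac d{\delta_1}\Big)^{\frac{5+3\alpha}2}.
\end{equation}
Choose $n$ so that $\theta\min\{\delta,\delta_1\}<d\le\min\{\delta,\delta_1\}$. By \eqref{delta}, $\Nu\le C/\delta+C/\delta_1$, which is (ii). For $\alpha=\frac13$ we have $1/\delta_1=(\lambda\Ra^2)^{1/6}\le C/\delta$, which gives (i).
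\end{proof}

\begin{proof}[Proof of Theorem \ref{th.cont}]
Here $\ep=1$, and Lemma \ref{lem.flux} (iii) gives $E\le C\,\Ra\,\Nu$. So \eqref{Sbound} holds with $\lambda=1$. Fix a smooth function $\xi$ with $\xi=1$ on $\Gamma_1$ and $\xi=0$ on $\Gamma_0$, and take $\tau=\xi\tau_d$ in \eqref{flux2}. We have $\|\nabla\tau\|^2\le C/d$ and
\[
|u\cdot\nabla\tau|\le C|u\cdot\nabla\tau_d|+C|u|{\bf 1}_{N_{d/4}} .
\]
Proposition \ref{prop.normal} then leads to \eqref{final} with $\delta_1=\Ra^{-2/(5+3\alpha)}$. We conclude by taking $d=r_n$ between $\theta\min\{\delta,\delta_1,r_0\}$ and $\min\{\delta,\delta_1,r_0\}$. The particular cases follow as in Remark \ref{rem.ex}.
\end{proof}

\subsection{Proof of Theorem \ref{th.Pr}}

Now $\Pra<\infty$, and $u$ differs from $U=\Ra\,\G(T{\bf e}_3)$. The next lemma shows that the two fields transport almost the same heat.

\begin{lemma}\label{lem.inertia}
Let $b\in W^{1,\infty}(\Omega)^3$. Assume that there are $A\ge1$ and a measurable function $m:\Omega\to(0,1]$ such that
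\[
\|\varphi/m\|\le A\|\nabla\varphi\|\ \mbox{ for all }\varphi\in H^1_0(\Omega),\qquad|b|+m|\nabla b|\le A\min\{m^{-1},\Ra^{1/2}\}.
\]
Then
\[
\Big|\av{\int_\Omega T(u-U)\cdot b}\Big|\le C\,\frac{\Ra}{\Pra}\,\Nu,
\]
where $C$ depends only on $A$ and on $\T$, or on $A$ and on the container.
\end{lemma}

\begin{proof}
Let $W(t)=\G(T(t)b)$. The assumptions give $\|\nabla W(t)\|\le C$. By \eqref{weakT}, $\partial_tW=\G(b\,\partial_tT)\in L^2_{loc}([0,\infty);\V)$. So $W$ is an admissible test field for the momentum equation. The definitions of $W$ and $U$ give
\[
\int_\Omega\nabla u\cdot\nabla W=\int_\Omega Tb\cdot u,\qquad\Ra\int_\Omega TW_3=\int_\Omega\nabla U\cdot\nabla W=\int_\Omega Tb\cdot U .
\]
Since $\int_\Omega u(t)\cdot W(t)=O(t^{1/2})$ as $t\to\infty$, testing with $W$ yields
\[
\av{\int_\Omega T(u-U)\cdot b}=\frac1{\Pra}\av{\int_\Omega u\cdot\partial_tW-\int_\Omega(u\cdot\nabla u)\cdot W}.
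\]
By the Sobolev inequality, the last integral is at most $C\|\nabla u\|^2$ in absolute value. In a layer we apply that inequality in $\T\times(0,1)$, so its constant does not depend on the walls.

Next let $Y=\G u$, so that $\|\nabla Y\|\le C\|\nabla u\|$. Then
\[
\int_\Omega u\cdot\partial_tW=\int_\Omega\nabla Y\cdot\nabla\partial_tW=\int_\Omega(Tu-\nabla T)\cdot\nabla(b\cdot Y).
\]
We have $|\nabla(b\cdot Y)|\le A\min\{m^{-1},\Ra^{1/2}\}(|\nabla Y|+|Y|/m)$. We use the factor $m^{-1}$ against $u$ and the factor $\Ra^{1/2}$ against $\nabla T$. This gives
\[
\Big|\int_\Omega u\cdot\partial_tW\Big|\le C\big(\|\nabla u\|+\Ra^{1/2}\|\nabla T\|\big)\|\nabla u\| .
\]
By Lemma \ref{lem.flux} (iii), both averages are at most $C\,\Ra\,\Nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.Pr}]
Proposition \ref{prop.weight} and Section \ref{sec.small} apply to $U$ without change. Apart from these, the proofs of Theorems \ref{th.lip}--\ref{th.cont} use only the three inequalities
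\begin{equation}\label{three}
\begin{gathered}
\av{\int_\Omega TU_3}\le C\,\Nu,\qquad\av{\int_\Omega gTU_3}\le C\,\Nu\log\frac2r,\\
\Nu\le C\|\nabla\tau\|^2+C\av{\int_\Omega|U\cdot\nabla\tau|}.
\end{gathered}
\end{equation}
The first one controls the energy, because $\|\nabla U\|^2=\Ra\int_\Omega TU_3$.

In Subsection \ref{subsec.inf} these inequalities are needed only at scales $r,d\ge c\,\Ra^{-1/2}$. Indeed $\delta\ge\Ra^{-1/2}$ and $\delta_1\ge c(\Ra^2\log\Ra)^{-1/5}\ge c\,\Ra^{-1/2}$. At such scales Lemma \ref{lem.inertia} applies, with $A$ independent of $\Ra$ and $\ep$, in each of the following cases.
\begin{itemize}
\item For $b={\bf e}_3$, take $m=1$ and use the Poincar\'e inequality.
\item For $b=g(x_3){\bf e}_3$ and $b=\nabla(\chi(x_3/r))$, take $m=x_3$. Use Hardy's inequality in $x_3$ and \eqref{gbounds}.
\item For $b=\nabla\tau_d$ and $b=\nabla(\xi\tau_d)$, take $m=d$ in $N_{d/4}$ and $m=1$ elsewhere. By \eqref{fub} and \eqref{poinc}, $\|\varphi\|_{L^2(N_{d/4})}\le Cd\|\nabla\varphi\|$ for $\varphi\in H^1_0(\Omega)$.
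\end{itemize}
If $\Pra\ge C_*\Ra$ with $C_*$ large, the error in Lemma \ref{lem.inertia} is at most $\Nu/4$ in all these cases. The first two inequalities in \eqref{three} then follow from Lemma \ref{lem.flux} (iii) and (ii). For the third, \eqref{flux1} gives
\[
\Nu\le\Nu^{1/2}\|\nabla\tau\|+\av{\int_\Omega|U\cdot\nabla\tau|}+\frac{\Nu}4,
\]
and Young's inequality completes the proof.
\end{proof}

\appendix
\section{The Stokes equations in the half-space}\label{app}

\begin{lemma}\label{lem.half}
{\rm(i)} For $a\in H^{1/2}(\R^2)^3$ there is a solution $w$ of the homogeneous Stokes equations in $\R^3_+$ with trace $a$, such that $\nabla w\in L^2(\R^3_+)$ and
\[
\sup_{y_3>0}\|w(\cdot,y_3)\|_{L^2(\R^2)}\le C\|a\|_{L^2(\R^2)} .
\]
{\rm(ii)} For $f\in L^2(B_1^+)^3$, extended by zero, there is a solution $w$ of the Stokes equations in $\R^3_+$ with force $f$ and zero trace, such that $\|w\|_{H^1(B_1^+)}\le C\|f\|_{L^2}$.

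\noindent{\rm(iii)} Let $v\in H^1(B_{1/3}^+)^3$ be a weak solution of the homogeneous Stokes equations that vanishes on $\{y_3=0\}$. Then $\|v\|_{C^3(\overline{B_{1/4}^+})}\le C\|v\|_{L^2(B_{1/3}^+)}$.

All the constants are absolute.
\end{lemma}

\begin{proof}
For (i), use the Fourier transform in $y'$ and set
\[
\hat w(\xi,y_3)=e^{-|\xi|y_3}\big(\hat a+y_3\,(-i\xi,|\xi|)\,c(\xi)\big),\qquad c(\xi)=\hat a_3-\frac{i\xi}{|\xi|}\cdot\hat a',
\]
with pressure $2|\xi|c(\xi)e^{-|\xi|y_3}$. The equations are checked by direct computation, and the bounds follow from Plancherel's theorem. Part (ii) follows from the Lax--Milgram lemma in the space of solenoidal fields with zero trace and square-integrable gradient. Part (iii) is the classical regularity estimate at a flat boundary; see \cite{GM} and \cite[Appendix A]{HP}.
\end{proof}

\end{document}
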